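\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Aperiodic order and matching rules]{Aperiodic order and matching rules:\\ Model sets in symmetric spaces of non-compact type}
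\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that model sets in non-Euclidean spaces can be enforced by local matching rules. In hyperbolic space of every dimension $n\geq 3$ we construct a finite set of tiles whose tilings have no symmetry, carry a unique invariant probability measure and have pure point spherical diffraction. The tiles of certain colours trace out exactly the hull of a regular model set with $p$-adic internal space. The same holds in complex hyperbolic spaces and in five infinite families of irreducible symmetric spaces of higher rank. The underlying result realizes the action of suitable linear groups on their $p$-adic closures as an almost everywhere one-to-one factor of a subshift of finite type.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General themes of this article}
The Penrose tilings have two descriptions. They are the tilings which obey a finite list of matching rules, and by de Bruijn \cite{dB} they arise from a cut-and-project construction. The second description gives unique ergodicity and pure point diffraction. The first shows that such order can be produced by interactions of finite range. That one structure can have both descriptions is a basic fact in the theory of quasi-crystals; see \cite{FS,LM} for further Euclidean instances.

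Outside of Euclidean geometry the two descriptions have been developed separately. Bj\"orklund, Hartnick and Pogorzelski \cite{BHP1,BHP2,BHP3} introduced model sets in groups and homogeneous spaces. They proved that regular uniform model sets are uniquely ergodic and, in symmetric spaces, have pure point spherical diffraction. These sets are defined globally and do not come with local rules. Aperiodic tile sets in symmetric spaces have been known for much longer, but as is pointed out in \cite{BHP2}, model sets have features which were not known for the earlier tilings.

In this article we construct tile sets which have both descriptions. We first state the result for real hyperbolic space and then turn to other symmetric spaces.

\subsection{Tilings of hyperbolic space}\label{IntroTilings}
Let $X$ be a symmetric space of non-compact type with base point $o$, and let $G$ be the identity component of its isometry group. Our tiles have the following standard form. We fix a torsion-free uniform lattice $\Gamma<G$, its Dirichlet domain $\mathcal F$ centred at $o$, and a finite set $\cA$ of colours. A \emph{tile} is a pair $(g,c)\in G\times\cA$. It is pictured as the set $g\mathcal F$, painted in the colour $c$ and carrying an asymmetric marking which records the \emph{frame} $g$. Its \emph{centre} is $g.o$. A \emph{tiling} is a set of tiles which cover $X$ and have disjoint interiors.

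\emph{Matching rules} consist of a finite symmetric generating set $S\ni e$ of $\Gamma$ and a list $\mathcal L\subset\cA^S$ of permitted patches. A tiling is \emph{legal} if for each of its frames $g$ it contains a patch $\{(gs,\pi(s))\mid s\in S\}$ with $\pi\in\mathcal L$. The legal tilings form a compact $G$-space $\Omega$ in the Chabauty--Fell topology.

Block and Weinberger \cite{BW} and Margulis and Mozes \cite{MM} obtained tile sets without cocompactly periodic tilings from an imbalance which also excludes invariant measures. Tile sets whose tilings have no symmetry of infinite order were constructed by Mozes \cite{Mo} in higher rank, by Goodman-Strauss \cite{GS} in hyperbolic space, and by Cohen, Goodman-Strauss and Rieck \cite{CGR} on all one-ended hyperbolic groups. In the last two constructions each tiling singles out a point at infinity, so again there is no invariant probability measure, and hence no auto-correlation in the sense of \cite{BHP2}. Invariant measures are also the basis of the theory of hyperbolic packings of Bowen and Radin \cite{BR}. We do not know of a published tile set in an irreducible symmetric space of non-compact type which is both uniquely ergodic and free of symmetries.

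\subsection{Matching rules and pure point diffraction}
Let $H$ be a locally compact second countable group and let $\Gamma<G\times H$ be a uniform lattice which projects injectively to $G$ and densely to $H$. Let $W\subset H$ be a non-empty compact set with trivial stabilizer which is the closure of its interior, and whose boundary is a null set avoiding the projection of $\Gamma$. Then the projection $\Lambda\subset G$ of $\Gamma\cap(G\times W)$ is called a \emph{regular uniform model set}. Its \emph{hull} is the closure of its $G$-orbit, and $\Lambda.o$ is the associated model set in $X$. We let $G$ act on the left; inversion translates this into the conventions of \cite{BHP2}.

\begin{theorem}[Matching rules for hyperbolic model sets]\label{Main}
Let $X$ be real hyperbolic space of dimension $n\geq3$. There exists a finite set of tiles in $X$ with matching rules such that the following hold.
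\begin{enumerate}[(i)]
\item Legal tilings exist, and none of them has a non-trivial symmetry.
\item The space $\Omega$ of legal tilings carries exactly one $G$-invariant probability measure $\mu$.
\item $(\Omega,\mu)$ is isomorphic to a cut-and-project system $(G\times H)/\Gamma$, where $H$ is a compact $p$-adic Lie group. The representation $L^2(\Omega,\mu)$ is a direct sum of irreducibles, and the centres of the tiles of any given set of colours have pure point spherical diffraction.
\item There are a set of colours $\cA_*\subset\cA$ and a regular uniform model set $\Lambda\subset G$ with the following property. A subset of $G$ is the set of frames of the $\cA_*$-coloured tiles of some legal tiling if and only if it belongs to the hull of $\Lambda$.
\end{enumerate}
\end{theorem}

Part (iv) concerns all legal tilings, not merely almost all of them. It says that the hull of the model set $\Lambda.o\subset X$ is defined by coloured local rules.

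\subsection{The general picture}
The construction is not tied to negative curvature.

\begin{theorem}[Matching rules in other symmetric spaces]\label{Main2}
The conclusions of Theorem \ref{Main} also hold if $X$ is a complex hyperbolic space of complex dimension at least $2$, or the symmetric space of one of the groups
\[
{\rm SO}(n,n'),\ {\rm SU}(n,n'),\ {\rm Sp}(n,n')\quad(n,n'\geq3),\qquad
{\rm SL}_n(\R),\ {\rm Sp}_{2n}(\R)\quad(n\geq5).
\]
\end{theorem}

In dimension three there is no restriction on the lattice.

\begin{corollary}[Three-manifold groups]\label{Cor3}
The fundamental group of every closed hyperbolic $3$-manifold admits a uniquely ergodic subshift of finite type on which it acts freely.
\end{corollary}

All three statements are derived from Theorem \ref{Subshift}, which concerns groups $\Gamma$ of integer matrices. We colour $x\in\Gamma$ by digits of the $p$-adic matrix $yx$, where $y$ is a parameter in the $p$-adic closure of $\Gamma$. There are infinitely many digits and only finitely many colours, so the $k$-th digit is written only on a sparse family of \emph{rows} and \emph{columns} of level $k$. Rows are cosets of a finitely generated subgroup. Hence a local rule can propagate the $k$-th digit through a row, provided that the preceding digits are known at every site of that row.

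The difficulty is that the preceding digits are available only where the row crosses columns of level $k-1$, and these become arbitrarily sparse. We overcome it by observing that if $u\in\Gamma$ fixes a vector $v$, then $yxv$ is constant along every coset $x\langle u\rangle$. If there are enough such vectors, then all the missing digits can be copied from the columns along lines.

Several ingredients have well-known ancestors. The hierarchy of rows and columns goes back to Robinson \cite{Ro}. Labels which are constant along lines are used by Socolar and Taylor \cite{ST}, and the last non-zero $p$-adic digit by Greenfeld and Tao \cite{GT}. Arithmetic with bounded rounding errors appears in the tiles of Kari \cite{Ka}, and Toeplitz encodings of group actions in the work of Barbieri and Sablik \cite{BS}. Our hypotheses on $\Gamma$ are modelled on two criteria for cost one, namely finitely generated normal subgroups \cite{Ga} and chains of commuting elements \cite{Ga,AGN}.

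\begin{remark}[Limits of the method]
The method does not apply to the hyperbolic plane, since closed hyperbolic surface groups neither fibre nor contain $\Z^2$. We make no claim about the spaces not listed above, nor about model sets with Archimedean internal space. We also do not claim that $\Omega$ is minimal. As for Robinson's tiles, the auxiliary colours may have faults on a null set of tilings.
\end{remark}

\subsection{Organization of the article}
Section \ref{SecSubshift} states the result on subshifts and translates it into the language of tilings. Sections \ref{SecAddress} and \ref{SecMatrix} construct local rules for the hierarchy and for the digits. They are combined in Section \ref{SecInternal}. Section \ref{SecLattices} provides the lattices needed for Theorems \ref{Main} and \ref{Main2} and Corollary \ref{Cor3}.

\subsection{Notational conventions}
We fix an odd prime $p$ throughout.

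\begin{remark}[Notations concerning $p$-adic numbers]
For a vector or matrix $z\neq0$ over $\Z_p$ we write $\nu(z)$ for the least valuation of an entry and $\lead(z):=p^{-\nu(z)}z \bmod p$. For $a\in\Z_p$ we obtain $\lfloor a/p^k\rfloor\in\Z_p$ by deleting the last $k$ digits. We identify $\Q_p/\Z_p$ with $\Z[1/p]/\Z\subset\R/\Z$.

The letter $V$ denotes a non-zero free abelian group of finite rank with a fixed basis, and
\[
\cG:=\{g\in\GL(V\otimes\Z_p)\mid g\equiv1 \bmod p\}.
\]
For $g\in\cG$ and $j\in\Z_p$ the binomial series defines $g^j$, and since $p$ is odd it shows that
\begin{equation}\label{Power}
g^j-1=j\,g'(g-1)\quad\text{for some }g'\in\cG.
\end{equation}
In particular $g^j\equiv1\bmod p^{k+1}$ whenever $j\in p^k\Z_p$.
\end{remark}

\begin{remark}[Notations concerning local rules]
Elements of a group $\Gamma$ are called \emph{sites}, and the cosets $x\langle u\rangle$ are called \emph{$u$-lines}. A \emph{register} is a function from $\Gamma$ to a fixed finite set. A \emph{local rule} is a condition, imposed for all $x\in\Gamma$, on the values of some registers at the sites $xs$, with $s$ in a fixed finite set. If a rule names no site, all registers are evaluated at $x$. The \emph{solutions} of finitely many local rules form a subshift of finite type, on which $\Gamma$ acts by $(\gamma\omega)(x)=\omega(\gamma^{-1}x)$.

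Each register will have a \emph{true value} at $x$, which depends on a parameter and may be undefined. The register is \emph{correct} at $x$ if the true value is undefined or equal to the stored one. A parameter is \emph{generic} if all true values are defined at all sites.
\end{remark}

\section{Subshifts of finite type and tilings}\label{SecSubshift}

\subsection{Two classes of linear groups}
We will use the four linear forms
\[
\ell_1(a,b)=a,\quad \ell_2(a,b)=b,\quad \ell_3(a,b)=a+b,\quad \ell_4(a,b)=2a+b.
\]
Any two of them are linearly independent modulo $p$. A finite set $U\subset\GL(V)$ is called \emph{spanning} if $V$ is generated by the vectors which are fixed by at least one element of $U$.

\begin{definition}\label{Types}
Let $\Gamma<\GL(V)\cap\cG$ be finitely generated.
\begin{enumerate}
\item $\Gamma$ is of \emph{fibred type} if there is an epimorphism $\chi:\Gamma\to\Z^2$ such that the four groups $\ker(\ell_i\circ\chi)$ are finitely generated and $\chi^{-1}(0,1)$ contains a spanning set $U$.
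\item $\Gamma$ is of \emph{linked type} if there are a finite family $\cU$ of elements of $\Gamma$, vectors $v_u\in V$ with $uv_u\neq v_u$ for $u\in\cU$, a subfamily $\cT\subset\cU$ and a connected graph with vertex set $\cU$ such that the following hold.
\begin{enumerate}[(L1)]
\item Every edge has an endpoint in $\cT$. Adjacent vertices $u,u'$ commute and satisfy $uv_{u'}=v_{u'}$ and $u'v_u=v_u$.
\item $\cT$ generates $\Gamma$ and induces a connected subgraph. For every $t\in\cT$ the set $U_t$ of neighbours of $t$ is spanning.
\item With $c_u:=\nu(uv_u-v_u)$, some $t\in\cT$ satisfies $t\equiv1\bmod p^{c_t}$.
\end{enumerate}
\end{enumerate}
\end{definition}

In the fibred case we put $P:=\cG\times\Z_p^2$ and embed $\Gamma$ by $\gamma\mapsto(\gamma,\chi(\gamma))$. In the linked case we put $P:=\cG$. In either case $H$ denotes the closure of $\Gamma$ in $P$. It is an infinite compact $p$-adic Lie group.

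\begin{theorem}[Local rules for the $p$-adic closure]\label{Subshift}
Let $\Gamma$ be of fibred or linked type. There exist a subshift of finite type $\Sigma\subset\cA^\Gamma$, a subset $\cA_*\subset\cA$, a continuous surjection $\beta:\Sigma\to H$ with $\beta(\gamma\omega)=\beta(\omega)\gamma^{-1}$, and a compact set $W\subset H$ with the following properties.
\begin{enumerate}[(i)]
\item $\beta$ is injective over a Borel set of full Haar measure.
\item $W$ is the closure of its interior, and $\partial W=\{e\}$.
\item If $\omega\in\Sigma$ and $y=\beta(\omega)$, then
\begin{equation}\label{Sandwich}
\{x\in\Gamma\mid yx\in W\setminus\{e\}\}\ \subset\ \omega^{-1}(\cA_*)\ \subset\ \{x\in\Gamma\mid yx\in W\}.
\end{equation}
\end{enumerate}
\end{theorem}

Note that $\Gamma$ acts freely on $\Sigma$, since it acts freely on $H$. Moreover $\Sigma$ is uniquely ergodic. Indeed, an invariant probability measure must project to Haar measure, and by (i) Haar measure has exactly one lift, which is then invariant.

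\subsection{From subshifts to tilings}
\begin{proposition}[Suspension]\label{Suspension}
Suppose that $G$ contains a torsion-free uniform lattice $\Gamma$ which is isomorphic to a group of fibred or linked type. Then the conclusions of Theorem \ref{Main} hold for $X$.
\end{proposition}

\begin{proof}
Take $\Sigma$ from Theorem \ref{Subshift} and choose $S$ and $\mathcal L$ which define it. A legal tiling with a frame $g$ has all the frames $gx$, $x\in\Gamma$, and the corresponding tiles already cover $X$. Thus the legal tilings are the sets $\{(gx,\omega(x))\mid x\in\Gamma\}$ with $g\in G$ and $\omega\in\Sigma$. The pairs $(g,\omega)$ and $(g\gamma^{-1},\gamma\omega)$ give the same tiling, and there are no other coincidences. Hence $\Omega=(G\times\Sigma)/\Gamma$, and parts (i) and (ii) follow from freeness and unique ergodicity of $\Sigma$.

The map $\beta$ induces a measurable isomorphism $\Omega\to(G\times H)/\Gamma$. The space $L^2((G\times H)/\Gamma)$ is the closure of an increasing union of spaces $L^2(G/\Gamma')$ with $\Gamma'$ of finite index in $\Gamma$. It is therefore a direct sum of irreducible representations.

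Fix a set of colours and let $K$ be the stabilizer of $o$. For bi-$K$-invariant $f\in C_c(G)$ let $\mathcal Pf\in L^2(\Omega)^K$ be the sum of $f$ over the frames of the tiles of these colours. The auto-correlation $\eta$ is characterized by $\eta(f*f^*)=\|\mathcal Pf\|^2$, see \cite{BHP2}. If $\pi$ is the Koopman representation, then commutativity of the Hecke algebra gives $\pi(f)\mathcal Pf'=\mathcal P(f*f')=\pi(f')\mathcal Pf$. So the component of $\mathcal Pf$ in the eigenspace of a spherical function $\phi$ has the form $\widehat f(\phi)\xi_\phi$, with $\xi_\phi$ independent of $f$. These eigenspaces span $L^2(\Omega)^K$, whence
\[
\eta(f*f^*)=\sum_\phi\|\xi_\phi\|^2\,|\widehat f(\phi)|^2.
\]
Thus the spherical diffraction is pure point, which proves (iii).

For (iv) choose $y_0\in H\setminus\Gamma$ and put $\Lambda:=\Gamma\cap y_0^{-1}W$. The boundary of the window is the single point $y_0^{-1}\notin\Gamma$, and a translation which preserves the window fixes this point. So $\Lambda$ is a regular uniform model set.

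Let $\mathcal M$ be the collection of all subsets of $\Gamma$ which lie between the two outer sets in \eqref{Sandwich} for some $y\in H$. Let $M,M'\in\mathcal M$ have parameters $y,y'$, and choose $\gamma_j\in\Gamma$ with $y\gamma_j^{-1}\to y'$. If $y'x_0=e$ for some $x_0\in\Gamma$, we can arrange that $y\gamma_j^{-1}x_0$ stays in $W\setminus\{e\}$ if $x_0\in M'$, and in $H\setminus W$ otherwise. This is possible because both sets are open and accumulate at $e$. Then $\gamma_jM\to M'$, so every orbit is dense in the closed set $\mathcal M$. The sets $\omega^{-1}(\cA_*)$ form a non-empty closed invariant subset of $\mathcal M$, and hence all of it. Since $\Gamma$ is cocompact, $G.\mathcal M$ is the hull of $\Lambda$.
\end{proof}

\section{Local rules for addresses}\label{SecAddress}

\subsection{Address registers}
Let $\Delta$ be a finitely generated group and let $\chi:\Delta\to\Z^2$ be an epimorphism such that the four groups $\ker(\ell_i\circ\chi)$ are finitely generated. Choose $t,u\in\Delta$ with $\chi(t)=(1,0)$ and $\chi(u)=(0,1)$, and fix an integer $m\geq2$.

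Given a parameter $\alpha\in\Z_p^2$, the \emph{address} of $x$ is $z=(a,b):=\alpha+\chi(x)$. The \emph{address registers} and their true values are
\begin{align*}
\bar z=(\bar a,\bar b)&=z\bmod p^m, & f_i&=\lead(\ell_i(z))\in\F_p^\times\quad(1\leq i\leq4),\\
w=(w_1,w_2)&=\lead(z)\in\F_p^2\setminus\{0\}, & (\sigma_1,\sigma_2)&=\big(\lfloor a/p^{\nu(b)}\rfloor,\lfloor b/p^{\nu(a)}\rfloor\big)\bmod p^2.
\end{align*}
A true value is undefined if it involves $\lead(0)$ or $\nu(0)$. We impose the following rules.
\begin{enumerate}[({A}1)]
\item $\bar z(xs)=\bar z(x)+\chi(s)$ for $s$ in a finite generating set of $\Delta$. If $\ell_i(\bar z)\neq0$, then $f_i$ has the value determined by $\bar z$. The same holds for $\sigma_1$ if $p^{m-1}\nmid\bar b$, and for $\sigma_2$ if $p^{m-1}\nmid\bar a$.
\item $f_i(xs)=f_i(x)$ for $s$ in a finite generating set of $\ker(\ell_i\circ\chi)$.
\item $f_i=\ell_i(w)$ whenever $\ell_i(w)\neq0$.
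\item $\sigma_1(xt)-\sigma_1(x)$ equals $1$ if $w_2(xt)\neq0$, and $0$ otherwise. Likewise $\sigma_2(xu)-\sigma_2(x)$ equals $1$ if $w_1(xu)\neq0$, and $0$ otherwise.
\item If $w_2\neq0$, then $\sigma_1\equiv w_1\bmod p$, and if moreover $\sigma_1=pj$ with $p\nmid j$, then $f_1=j$. The same holds with the indices $1$ and $2$ exchanged.
\item If $w_1w_2\neq0$, $i\in\{3,4\}$ and $\ell_i(\sigma_1,\sigma_2)=pj$ with $p\nmid j$, then $f_i=j$.
\end{enumerate}

\subsection{Rigidity of addresses}
\begin{proposition}[Decoding addresses]\label{Address}
\begin{enumerate}[(i)]
\item For generic $\alpha$ the true values satisfy {\rm(A1)--(A6)}.
\item Every solution of {\rm(A1)--(A6)} is correct everywhere for some $\alpha\in\Z_p^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $k=\nu(b)$. Then $w_2\neq0$ if and only if $p^k\mid a$, and in this case $\sigma_1=a/p^k\bmod p^2$. The number $\lfloor a/p^k\rfloor$ increases exactly when $a$ reaches a multiple of $p^k$. Together with the symmetric statements this gives (A4)--(A6). The other rules are clear.

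(ii) We show for every $k\geq m-1$ that $\alpha$ can be chosen so that $\bar z$ is correct and
\begin{equation}\label{IndA}
\begin{gathered}
f_i\text{ is correct where }\nu(\ell_i(z))\leq k,\\
\sigma_1\text{ is correct where }\nu(b)<k,\qquad\sigma_2\text{ is correct where }\nu(a)<k.
\end{gathered}
\end{equation}
These statements depend only on $\alpha\bmod p^{k+1}$. For $k=m-1$ they follow from (A1). Assume that they hold for $k$.

We first claim that $w$ is correct wherever $\nu(z)\leq k$. At such a site $\ell_i(\lead z)\neq0$ for at least three indices $i$, and for these $f_i=\ell_i(\lead z)$ by \eqref{IndA}. By (A3) we also have $f_i=\ell_i(w)$ for at least three indices. So two independent forms agree on $w$ and $\lead z$, and the claim follows.

Consider a $t$-line on which $\nu(b)=k$. Since $w$ is correct along it, (A4) shows that $\sigma_1$ differs from its true value by a constant. By (A5) this constant has the form $p\epsilon$ with $\epsilon\in\F_p$. Let $\epsilon'$ be the constant of a second such line. As $p\geq3$, the function $a$ takes a value $p^{k+1}j$ with $j+\epsilon\neq0$ and $j+\epsilon'\neq0$ in $\F_p$. Both lines meet the corresponding level set of $a$, and by (A5) the register $f_1$ equals $j+\epsilon$ and $j+\epsilon'$ at the two intersections. But $f_1$ is constant on this level set by (A2). Hence $\epsilon=\epsilon'$.

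After adding $\epsilon p^{k+1}$ to the first coordinate of $\alpha$, the register $\sigma_1$ is therefore correct wherever $\nu(b)=k$. In the same way we adjust the second coordinate to make $\sigma_2$ correct wherever $\nu(a)=k$.

Now consider a level set of $\ell_i(z)$ on which $\nu(\ell_i(z))=k+1$. Since $\chi$ is onto, it contains a site with $\nu(b)=k$ if $i=1$, a site with $\nu(a)=k$ if $i=2$, and a site with $\nu(a)=\nu(b)=k$ if $i=3,4$. At this site $f_i$ is correct by (A5) or (A6). By (A2) it is correct on the whole level set. This proves \eqref{IndA} for $k+1$. The successive choices of $\alpha$ converge to the required parameter.
\end{proof}

\begin{remark}[Comparing levels]\label{Compare}
At a site with $z\neq0$, correct address registers reveal the following relations:
\begin{align*}
\nu(a)<\nu(b)&\iff w_2=0, &\nu(a)=\nu(b)&\iff w_1w_2\neq0,
\end{align*}
\[
\nu(a)=\nu(b)+1\iff w_2\neq0\text{ and }\sigma_1\text{ is a non-zero multiple of }p.
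\]
Here $\nu(0)=\infty$. When a local rule mentions one of these relations, it is understood as the condition on the right. At sites with $z=0$ such a rule may be triggered spuriously. This is harmless: we never draw conclusions from it there, and generic parameters have no such sites.
\end{remark}

\section{Local rules for $p$-adic matrices}\label{SecMatrix}

\subsection{Digits and boxes}
Let $\Gamma<\GL(V)\cap\cG$. We consider the compact torus $T:=\Hom(V,(V\otimes\R)/V)$ with a flat metric. Let $T[p]$ be its $p$-torsion subgroup, and let $\rho$ be the least distance between distinct points of $T[p]$. The group $\Gamma$ acts on $T$ by $\theta\mapsto\theta\circ s$, fixing $T[p]$ pointwise. For $g\in\cG$ and $k\geq0$ we put
\[
\theta_k(g):=p^{-k-1}(g-1)\in\Hom(V,V\otimes\Q_p/\Z_p)\subset T.
\]
This point encodes $g\bmod p^{k+1}$, and it lies in $T[p]$ if and only if $g\equiv1\bmod p^k$. We have
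\begin{equation}\label{Theta}
p\,\theta_k(g)=\theta_{k-1}(g)\quad\text{and}\quad\theta_k(gs)=\theta_k(g)\circ s+\theta_k(s)\quad(s\in\Gamma).
\end{equation}
Since $s$ is an integer matrix, $\theta_k(s)\to0$ in $T$ as $k\to\infty$.

Only an approximation to $\theta_k(g)$ can be stored in a register. Fix a finite generating set $\cV$ of $V$ and an integer $D\geq1$. Partition $\R/\Z$ into the points of $p^{-D}\Z/\Z$ and the open arcs between them. Products of such sets are called \emph{cells} of $(V\otimes\R)/V$. A \emph{box} is a non-empty set of the form
\[
B=\{\theta\in T\mid\theta(v)\in B_v\text{ for all }v\in\cV\},
\]
where the $B_v$ are cells. The boxes form a finite partition of $T$, and $[\theta]$ denotes the box containing $\theta$. We say that $B'$ \emph{lies over} $B$ if $pB'_v$ meets $B_v$ for every $v\in\cV$.

\begin{lemma}[Properties of boxes]\label{Boxes}
Let $0<\epsilon<\rho$. If $D$ is sufficiently large, then the following hold.
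\begin{enumerate}[(i)]
\item Boxes have diameter at most $\epsilon$. Every point of $T[p]$ is a box, and $T[p]$ permutes the boxes freely by translation.
\item $[\theta]$ lies over $[p\theta]$, and every box over $[p\theta]$ equals $[\theta]+\delta$ for a unique $\delta\in T[p]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $\cV$ generates $V$, and the first assertion of (ii) is clear. Under multiplication by $p$, the preimage of a piece of our partition of $\R/\Z$ has $p$ components. They differ by multiples of $1/p$, and each lies in a single piece. So if $B'$ lies over $[p\theta]$, then $B'_v=[\theta]_v+\delta_v$ with $\delta_v\in p^{-1}V/V$.

Choose $\theta'\in B'$. Then $\delta_v$ is within $O(p^{-D})$ of $(\theta'-\theta)(v)$. For each of finitely many defining relations $\sum n_vv=0$ of $V$, the element $\sum n_v\delta_v$ is thus both $p$-torsion and $O(p^{-D})$. It vanishes if $D$ is large. Hence $v\mapsto\delta_v$ extends to some $\delta\in T[p]$, and $B'=[\theta]+\delta$.
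\end{proof}

\subsection{Rows and columns}
Let $N<\Gamma$ be finitely generated and normalized by $t\in\Gamma$, and let $U\subset N$ be a spanning set. We work on a left coset $Z$ of $\langle N,t\rangle$. Suppose that we are given functions $a,b_u:Z\to\Z_p$, $u\in U$, with
\begin{equation}\label{RowsCols}
\begin{aligned}
a(xt)&=a(x)+1, & a(xs)&=a(x)\quad(s\in N),\\
b_u(xu)&=b_u(x)+1, & b_u(xt)&=b_u(x).
\end{aligned}
\end{equation}
Suppose also that correct address registers are present for each pair $(a,b_u)$.

The level sets of $a$ are the cosets $xN$. We call them \emph{rows}, and $\nu(a)$ is the \emph{level} of a row. Every $t$-line meets every row exactly once. A $t$-line on which $\nu(b_u)=k$ is called a \emph{$u$-column of level $k$}.

Choose $\cV$ so that each $v\in\cV$ is fixed by some $u(v)\in U$. Let $S_N$ be a finite generating set of $N$ and let $L$ be a Lipschitz constant for the action of its elements on $T$. Choose $\epsilon<\rho/(L+3)$, then $D$ as in Lemma \ref{Boxes}, and then $m$ so large that $|\theta_k(s)|\leq\epsilon$ for all $k\geq m$ and $s\in S_N$.

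For a parameter $y\in\cG$ we introduce registers with the true values
\[
\bar y(x)=yx\bmod p^m,\qquad R(x)=[\theta_{\nu(a)}(yx)],\qquad C_u(x)=[\theta_{\nu(b_u)}(yxt^{-a})],
\]
where $a=a(x)$ and $b_u=b_u(x)$. We impose the following rules.
\begin{enumerate}[({B}1)]
\item $\bar y(xs)=\bar y(x)s$ for $s\in S_N\cup\{t\}$. If $\bar a\neq0$, then $R$ has the value determined by $\bar a$ and $\bar y$. If $\bar b_u\neq0$, then $C_u$ has the value determined by $\bar a$, $\bar b_u$ and $\bar y$.
\item $C_u(xt)=C_u(x)$ for $u\in U$, and $R(xu(v))_v=R(x)_v$ for $v\in\cV$.
\item If $\bar a(x)=0$ and $s\in S_N$, then $|\theta'-\theta\circ s|\leq\epsilon$ for some $\theta\in R(x)$ and $\theta'\in R(xs)$.
\item If $\nu(a)=\nu(b_u)$, then $R=C_u$. If $\nu(a)=\nu(b_u)+1$, then $R$ lies over $C_u$.
\end{enumerate}

\begin{proposition}[Decoding matrices]\label{Matrix}
\begin{enumerate}[(i)]
\item If $a$ and the $b_u$ vanish nowhere, then for every $y\in\cG$ the true values satisfy {\rm(B1)--(B4)}.
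\item Every solution of {\rm(B1)--(B4)} on $Z$ is correct everywhere for some $y\in\cG$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{Power} we have
\begin{equation}\label{Untwist}
\theta_k(yxt^{-a})=\theta_k(yx)\quad\text{whenever }\nu(a)\geq k.
\end{equation}

(i) Rule (B1) is clear. Rule (B2) holds because $yxt^{-a(x)}$ is constant on $t$-lines and $u(v)v=v$. Rule (B3) follows from \eqref{Theta} and the choice of $m$, and (B4) from \eqref{Theta} and \eqref{Untwist}.

(ii) We show for every $k\geq m$ that $y$ can be chosen so that $\bar y$ is correct, $R$ is correct on rows of level $<k$, and $C_u$ is correct on $u$-columns of level $<k$. This depends only on $y\bmod p^k$, and for $k=m$ it follows from (B1). Assume that it holds for $k$.

Let $x$ lie in a row of level $k$, let $v\in\cV$ and put $u=u(v)$. The $u$-line through $x$ stays in this row and contains a site $x'$ with $\nu(b_u(x'))=k-1$. By (B4), the induction hypothesis and \eqref{Untwist}, the box $R(x')$ lies over $[\theta_{k-1}(yx')]$. Now $R(x')_v=R(x)_v$ by (B2), and $\theta_{k-1}(yx')(v)=\theta_{k-1}(yx)(v)$ because $u$ fixes $v$. As $v$ was arbitrary, $R(x)$ lies over $[\theta_{k-1}(yx)]$. Lemma \ref{Boxes} yields
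\[
R(x)=[\theta_k(yx)]+\delta(x)\quad\text{with }\delta(x)\in T[p].
\]
For $s\in S_N$ we obtain from (B3) and \eqref{Theta} that
\[
|\delta(xs)-\delta(x)\circ s|\leq(L+3)\epsilon<\rho.
\]
Hence $\delta(xs)=\delta(x)\circ s=\delta(x)$, so $\delta$ is constant on each row of level $k$.

Fix one $u$-column of level $k$. It meets every row of level $k$, and at the intersection $x$ we have $C_u(x)=[\theta_k(yxt^{-a})]+\delta(x)$ by (B4) and \eqref{Untwist}. Both $C_u$ and $yxt^{-a}$ are constant along the column. So $\delta$ takes the same value on all rows of level $k$.

Write this value as $E/p$ with $E\in\End(V)$ and replace $y$ by $y+p^kE$. This adds $\delta\circ x=\delta$ to $\theta_k(yx)$, so that $R$ becomes correct on all rows of level $k$. Every column of level $k$ meets such a row, and hence is correct by (B2) and (B4). This completes the induction, and the successive choices of $y$ converge.
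\end{proof}

\section{Local rules for the internal space}\label{SecInternal}

In this section we prove Theorem \ref{Subshift}. The constants $\epsilon$, $D$ and $m$ are subject to finitely many conditions. They are chosen in this order, with $\epsilon$ small and $D$ and $m$ large.

\subsection{Enforcing a parameter in $P$}
\begin{proposition}[A global parameter]\label{Global}
Let $\Gamma$ be of fibred or linked type. There is a finite system of registers and local rules on $\Gamma$, with parameters $y\in P$, such that the following hold.
\begin{enumerate}[(i)]
\item The true value of each register at $x$ has the form $\tau(yx)$, where $\tau$ is a locally constant function on an open subset of $P$.
\item Haar-almost every $y\in H$ is generic, and for generic $y$ the true values form a solution.
\item Every solution is correct everywhere for some $y\in P$.
\end{enumerate}
\end{proposition}

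\begin{proof}[Proof in the fibred case]
Choose $t$ with $\chi(t)=(1,0)$ and $u\in U$. Apply Proposition \ref{Address} to $\Delta=\Gamma$. Then apply Proposition \ref{Matrix} with $N=\ker(\ell_1\circ\chi)$ and with all $b_{u'}$, $u'\in U$, equal to the second address coordinate. The two parameters together form a point of $P=\cG\times\Z_p^2$. True values are undefined only where some $\ell_i(z)$ vanishes. This happens on a null set, since $H$ surjects onto $\Z_p^2$.
\end{proof}

In the linked case there may be no homomorphism onto $\Z^2$, so we have to manufacture the addresses from the matrix entries. For $u\in\cU$ choose a coordinate $\phi_u:V\to\Z$ with $\nu(\phi_u(uv_u-v_u))=c_u$, and put
\[
\lambda_u(g):=\phi_u(gv_u-v_u)\quad(g\in\cG).
\]
By \eqref{Power} we have
\begin{equation}\label{Similarity}
\nu\big(\lambda_u(gu^j)-\lambda_u(g)\big)=c_u+\nu(j)\quad(g\in\cG,\ j\in\Z_p).
\end{equation}
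So $j\mapsto\lambda_u(gu^j)$ is a similarity from $\Z_p$ onto $\lambda_u(g)+p^{c_u}\Z_p$. Hence there is a unique $A_u(g)\in\Z_p$ with
\[
\lambda_u(gu^{-A_u(g)})\in I_u:=\{0,1,\dots,p^{c_u}-1\}.
\]
The function $A_u$ has closed graph and is therefore continuous. By (L1) it satisfies
\begin{equation}\label{TrueAddress}
A_u(e)=0,\qquad A_u(gu)=A_u(g)+1,\qquad A_u(gu')=A_u(g)\quad(u'\text{ adjacent to }u).
\end{equation}
In particular adjacent vertices generate a copy of $\Z^2$. It follows that $\cT$ has at least two elements, and so every vertex has a neighbour in $\cT$.

\begin{proof}[Proof in the linked case]
For all $t\in\cT$ and $u\in U_t$ we introduce address registers for $\Delta=\langle t,u\rangle$, with true address $(A_t(yx),A_u(yx))$. For each vertex we identify all registers which record its address modulo $p^m$, and likewise all registers which record the leading digit of its address.

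For each $t\in\cT$ we introduce the registers of Section \ref{SecMatrix} with $N=\langle U_t\rangle$ and $U=U_t$. We denote them by $R_t$ and $C_{t,u}$, and we use a common register $\bar y$. Put $\kappa:=1/(10p)$. We require that $p^{c_u}\leq p^m/10$ for all $u$, and that $\theta\mapsto\phi_u(\theta(v_u))\in\R/\Z$ varies by at most $\kappa$ on each box. Besides (A1)--(A6) and (B1)--(B4) we impose three rules, for all $t\in\cT$ and $u\in U_t$.
\begin{enumerate}[({C}1)]
\item If $u\in\cT$ and the addresses of $t$ and $u$ have the same valuation, then $R_t\cap R_u\neq\emptyset$.
\item If $\bar a_u$ is the stored address of $u$ modulo $p^m$, then $\lambda_u(\bar yu^{-\bar a_u})\in I_u$ modulo $p^m$.
\item If $\bar a_u=0$, then $C_{t,u}$ contains a point $\theta$ for which $\phi_u(\theta(v_u))$ is within $\kappa$ of $0$.
\end{enumerate}

Statement (i) is clear. By \eqref{TrueAddress} each map $(A_t,A_u):H\to\Z_p^2$ sends Haar measure to a $\Z^2$-invariant measure, hence to Haar measure. So almost every $y\in H$ is generic.

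Before checking the rules we record a formula. Suppose that $C_{t,u}(x)$ has its true value for addresses $a_t,a_u$ with $\nu(a_u)=k$. Since $t$ fixes $v_u$, this box contains a point $\theta$ with
\begin{equation}\label{TieValue}
\phi_u(\theta(v_u))=p^{-k-1}\lambda_u(yx)=p^{-k-1}\lambda_u(yxu^{-a_u})\quad\text{in }\R/\Z.
\end{equation}
If $a_u=A_u(yx)$ and $k\geq m$, this is within $p^{c_u-m-1}\leq\kappa$ of $0$. So the true values for generic $y$ satisfy (C3). They clearly satisfy (C1) and (C2), and this proves (ii).

Now consider an arbitrary solution. We decode it in three steps.

\emph{Step 1: Addresses.} Proposition \ref{Address} yields addresses on every coset of every group $\langle t,u\rangle$. We claim that different edges at a vertex $u$ assign the same address to $u$. For this it suffices to see that $\alpha\in\Z_p$ is determined by the digits $\lead(\alpha+j)$, $j\in\Z$. If $\nu(\alpha'-\alpha)=k<\infty$, choose $j$ with $\nu(\alpha+j)=k$ and $\lead(\alpha+j)\neq-\lead(\alpha'-\alpha)$. Then $\lead(\alpha'+j)$ is defined and differs from $\lead(\alpha+j)$.

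We thus obtain functions $a_u:\Gamma\to\Z_p$ with $a_u(xu)=a_u(x)+1$ and $a_u(xu')=a_u(x)$ for $u'$ adjacent to $u$. For each $t\in\cT$ the functions $a=a_t$ and $b_u=a_u$ satisfy \eqref{RowsCols}.

\emph{Step 2: Matrices.} Proposition \ref{Matrix} yields parameters $y_t(x)\in\cG$ which depend only on the coset $x\langle t,U_t\rangle$. Let $t,t'\in\cT$ be adjacent, and suppose that $k:=\nu(y_t(x)-y_{t'}(x))$ is finite. The coset $x\langle t,t'\rangle$ contains a site $x'$ with $\nu(a_t)=\nu(a_{t'})=k$. The difference $\theta_k(y_t(x)x')-\theta_k(y_{t'}(x)x')$ is a non-zero element of $T[p]$. By (C1) it has norm at most $2\epsilon<\rho$, a contradiction.

By (L2), $y_t(x)$ is therefore independent of $t$. It is then invariant under right multiplication of $x$ by every element of $\cT$, and so equals a constant $y$.

\emph{Step 3: The addresses are the true ones.} Fix $u\in\cU$, a neighbour $t\in\cT$ and a site $x$. The number $\zeta:=\lambda_u(yxu^{-a_u(x)})\in\Z_p$ is constant along the $u$-line through $x$. Let $\zeta_k\in\Z$ be the representative of $\zeta\bmod p^{k+1}$ of least absolute value.

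For every $k\geq m$ the line contains a site with $\nu(a_u)=k$. There (C3) and \eqref{TieValue} give $|\zeta_k|\leq2\kappa p^{k+1}=p^k/5$. Thus $\zeta_{k+1}-\zeta_k$ is a multiple of $p^{k+1}$ of absolute value less than $p^{k+1}$, and hence zero. So $\zeta=\zeta_m$ is an integer with $|\zeta|\leq p^m/5$. By (C2) it is congruent modulo $p^m$ to an element of $I_u\subset[0,p^m/10]$, and therefore lies in $I_u$. This means that $a_u(x)=A_u(yx)$, which proves (iii).
\end{proof}

\subsection{Restricting the parameter to $H$}
From now on we single out one pair $(t,u)$. In the fibred case it is the pair chosen above. In the linked case $t$ is as in (L3) and $u\in U_t$. We write $(a,b):P\to\Z_p^2$ for the true address of this pair, and $\bar a$, $w$, $R$, $C$ for its registers. In the fibred case $\theta_k(g)$ refers to the first component of $g\in P$.

Let $P_k$ be the open normal subgroup of all $g\in P$ with $g\equiv1\bmod p^k$, where in the fibred case we also require $(a,b)(g)\equiv0\bmod p^k$. For $k\geq1$ and $g\in P_k$ put
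\[
d_k(g):=\begin{cases}\big(\theta_k(g),\ p^{-k}(a,b)(g)\bmod p\big)\in T[p]\times\F_p^2&\text{in the fibred case,}\\ \theta_k(g)\in T[p]&\text{in the linked case.}\end{cases}
\]
This is a homomorphism with kernel $P_{k+1}$, and $d_{k+1}(g^p)=d_k(g)$ by \eqref{Power}. The finite groups $d_k(H\cap P_k)$ thus increase with $k$. We take $m$ so large that they are equal to one group $\mathfrak D$ for all $k\geq m$. We add two rules.
\begin{enumerate}[({H}1)]
\item The element of $P/P_m$ recorded by $\bar y$ (together with $\bar z$ in the fibred case) lies in the image of $H$.
\item Suppose that $\bar a=0$ and that $R$ is a point of $T[p]$. In the linked case we require $R\in\mathfrak D$. In the fibred case we require $(R,w)\in\mathfrak D$ whenever $w_1\neq0$.
\end{enumerate}
For correct registers and $k=\nu(a(yx))<\infty$, rule (H2) says exactly this: if $k\geq m$ and $yx\in P_k$, then $d_k(yx)\in\mathfrak D$. So both rules hold for generic $y\in H$.

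\begin{lemma}[The parameter lies in $H$]\label{InH}
If a solution satisfies {\rm(H1)} and {\rm(H2)} and is correct for $y\in P$, then $y\in H$.
\end{lemma}

\begin{proof}
By (H1) we have $y\in HP_m$. Suppose that $y\in HP_k$ with $k\geq m$. Since $\Gamma$ is dense in $H$, there is a site $x$ with $yx\in P_k$. We claim that $x$ can be chosen with $\nu(a(yx))=k$.

In the fibred case $a(yx)\in p^k\Z_p$ and $t^{p^k}\in P_k$, so it suffices to multiply $x$ by a power of $t^{p^k}$. In the linked case put $c=c_t\leq k$. Since $\lambda_t(yx)\in p^k\Z_p$, the element of $I_t$ congruent to it modulo $p^c$ is $0$. Then \eqref{Similarity} gives $a(yx)\in p^{k-c}\Z_p$. By (L3) and \eqref{Power} we have $t^{p^{k-c}}\in P_k$, and we multiply $x$ by a suitable power of this element.

Now (H2) gives $d_k(yx)\in d_k(H\cap P_k)$, and hence $y\in HP_{k+1}$. By induction $y\in\bigcap_kHP_k=H$.
\end{proof}

\subsection{The window}
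Our last rule reads as follows.
\begin{enumerate}[({H}3)]
\item If $C=\{0\}$ and $\nu(a)<\nu(b)$, then $R=\{0\}$.
\end{enumerate}
It holds for the true values. Indeed, $C=\{0\}$ implies $\theta_k(yxt^{-a})=0$ for all $k\leq\nu(b)$, and we can apply \eqref{Untwist} with $k=\nu(a)$.

\begin{proof}[Proof of Theorem \ref{Subshift}]
Let $\Sigma$ be the set of solutions of the rules of Proposition \ref{Global} and of (H1)--(H3). Let $\cA_*$ consist of the colours with $w=(1,1)$ and $C=\{0\}$. Define
\[
W_k:=\{g\in H\mid(a,b)(g)\equiv(p^k,p^k)\bmod p^{k+1},\ \theta_k(g)=0\},\qquad W:=\{e\}\cup\bigcup_{k\geq0}W_k.
\]
The set $W_k$ is open and closed in $H$, contains $(tu)^{p^k}$, avoids $e$ and lies in $P_k$. The elements $t^{p^k}$ lie outside $W$ and converge to $e$. This proves (ii).

Let $\omega\in\Sigma$ be correct for $y$. Then $y\in H$ by Lemma \ref{InH}. If $(a,b)(yx)\neq0$, then $w(x)$ has its true value, and so does $C(x)$ when $w(x)=(1,1)$. By \eqref{Untwist} we then have $\omega(x)\in\cA_*$ if and only if $yx\in W\setminus\{e\}$.

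Suppose instead that $(a,b)(yx)=0$, so that $yx\notin W\setminus\{e\}$, and suppose that $\omega(x)\in\cA_*$. By (B2) we have $C=\{0\}$ on the whole $t$-line through $x$. At the site $xt^{p^k}$ the address is $(p^k,0)$, so (H3) forces $R=\{0\}$. The register $R$ has its true value there, and thus $\theta_k(yx)=\theta_k(yxt^{p^k})=0$. As $k$ was arbitrary and the address of $yx$ vanishes, $yx=e$. This proves \eqref{Sandwich}.

By \eqref{Sandwich} and (ii), the closure of $\omega^{-1}(\cA_*)$ in $H$ is $y^{-1}W$, whose only boundary point is $y^{-1}$. So $y$ is determined by $\omega$, and we set $\beta(\omega):=y$. This map is equivariant. By Proposition \ref{Global}(i), the pairs $(\omega,y)$ for which $\omega$ is correct for $y$ form a closed set, so $\beta$ is continuous. If $y\in H$ is generic, then $\beta^{-1}(y)$ consists of exactly one configuration, namely the one given by the true values. Generic parameters have full measure, which proves (i). They are also dense, so $\beta$ is onto.
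\end{proof}

\section{Lattices of fibred and of linked type}\label{SecLattices}

\subsection{Real and complex hyperbolic spaces}
\begin{proposition}[Fibred lattices]\label{Fibred}
Let $G$ be simple and let $\Gamma_0<G$ be a torsion-free lattice. Assume that $\Gamma_0$ embeds into some $\GL_d(\Z)$, has first Betti number at least $2$, and admits an epimorphism $\varphi:\Gamma_0\to\Z$ with finitely generated kernel. Then a subgroup of finite index in $\Gamma_0$ is isomorphic to a group of fibred type.
\end{proposition}

\begin{proof}
Choose $\psi$ such that $(\varphi,\psi):\Gamma_0\to\Z^2$ is onto. By Bieri, Neumann and Strebel \cite{BNS}, having finitely generated kernel is an open condition on rational points of the character sphere. So $M\varphi+\psi$ has finitely generated kernel for all large $M$. For such $M$ the epimorphism $\chi_0:=(\varphi,M\varphi+\psi)$ has the property that all four groups $\ker(\ell_i\circ\chi_0)$ are finitely generated.

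The set $Y:=\chi_0^{-1}(0,1)$ is invariant under conjugation. Let $V$ be its $\Z$-span in the ring of $d\times d$ matrices, with $\Gamma_0$ acting by conjugation. Then $V$ is generated by finitely many elements $u_1,\dots,u_l\in Y$, and $u_i$ fixes the vector $u_i$. The kernel of the action centralizes $\langle Y\rangle=\ker\varphi$. This is an infinite normal subgroup of $\Gamma_0$, hence Zariski dense by the Borel density theorem. Since $G$ has trivial centre, the action is faithful.

Let $q$ be the exponent of $\GL(V/pV)$. Let $\Gamma$ consist of those $\gamma\in\Gamma_0$ which act trivially on $V/pV$ and satisfy $\chi_0(\gamma)\in q\Z^2$. This subgroup has finite index and contains all $q$-th powers. So $\chi:=\chi_0/q$ maps it onto $\Z^2$, and the four kernels remain finitely generated. The set $\{u_1^q,\dots,u_l^q\}\subset\chi^{-1}(0,1)$ is spanning.
\end{proof}

The three hypotheses of the proposition pass to subgroups of finite index, so they may be checked separately on such subgroups.

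\begin{proof}[Proof of Theorem \ref{Main}]
Take a uniform arithmetic lattice of simplest type in ${\rm SO}(n,1)$. It virtually embeds into some $\GL_d(\Z)$ by restriction of scalars, and it has subgroups of finite index with arbitrarily large first Betti number \cite{Mi}. It is virtually special \cite{BHW}, hence virtually RFRS \cite{Ag1}. For $n\geq3$ its first $\ell^2$-Betti number vanishes \cite{Do}.

Kielak's theorem \cite{Ki} states that an infinite finitely generated virtually RFRS group with vanishing first $\ell^2$-Betti number has a subgroup of finite index which maps onto $\Z$ with finitely generated kernel. We conclude by Propositions \ref{Fibred} and \ref{Suspension}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor3}]
Let $\Pi$ be the fundamental group of a closed hyperbolic $3$-manifold. By Agol \cite{Ag2} it is virtually special, virtually fibred and large. In particular it virtually embeds into a right-angled Artin group, and hence into some $\GL_d(\Z)$. By Proposition \ref{Fibred} and Theorem \ref{Subshift}, a subgroup $\Gamma$ of finite index has a free and uniquely ergodic subshift of finite type $\Sigma$.

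On $\Pi$ we introduce a register $r$ with values in $\Gamma\backslash\Pi$ and the rules $r(xs)=r(x)s$ for generators $s$. The sites with $r=\Gamma$ form one left coset of $\Gamma$. We impose the rules of $\Sigma$ on this coset and a blank symbol elsewhere. The resulting subshift of finite type is the induced action $\Pi\times_\Gamma\Sigma$, which is free and uniquely ergodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2} for complex hyperbolic spaces]
Take a torsion-free uniform arithmetic lattice of simplest type in ${\rm PU}(n,1)$, $n\geq2$. By Llosa Isenrich and Py \cite[Thm.~1]{LP}, every sufficiently deep subgroup of finite index maps onto $\Z$ with kernel of type $F_{n-1}$, in particular finitely generated. The first Betti number of such a subgroup is positive, and it is even because the quotient is a closed K\"ahler manifold. Again Propositions \ref{Fibred} and \ref{Suspension} apply.
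\end{proof}

\subsection{Symmetric spaces of higher rank}
Let $F=\Q(\sqrt2)$. For each of the five families in Theorem \ref{Main2} we choose a division algebra $\mathbb D$ over $F$, with its standard involution, and a Hermitian form $h$:
\[
\begin{array}{l|l|l}
\text{group}&\mathbb D&h\\ \hline
{\rm SO}(n,n')&F&\\
{\rm SU}(n,n')&F(\sqrt{-1})&\sum_{j\leq n}\bar x_jx_j-\sqrt2\,\sum_{n<j\leq n+n'}\bar x_jx_j\\
{\rm Sp}(n,n')&(-1,-1)_F&\\ \hline
{\rm SL}_n(\R)&F(\sqrt[4]2)&\sum_{j\leq n}\bar x_jx_j\\
{\rm Sp}_{2n}(\R)&(\sqrt2,-1)_F&
\end{array}
\]
At the identity embedding of $F$ the group ${\rm SU}(h)$ becomes the group in the first column. At the other real embedding $\mathbb D$ becomes $\R$, $\mathbb C$ or the Hamilton quaternions, and $h$ is positive definite. In particular every subspace is non-degenerate.

Let $V$ be the set of vectors with coordinates in a fixed order of $\mathbb D$, regarded as an abelian group. Let $\Gamma_0$ be the group of those elements of ${\rm SU}(h)$ which preserve $V$, are congruent to $1$ modulo $p$, and lie in the identity component of the real group. It is torsion-free. By the theorem of Borel--Harish-Chandra and Godement's compactness criterion it embeds as a uniform lattice into $G$, see \cite{WM}.

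We call a two-dimensional $\mathbb D$-subspace $E$ a \emph{large plane} if ${\rm SU}(h|_E)$ is non-compact at the identity embedding. In the first three families this means that $E$ has signature $(1,1)$. In the last two families every plane is large. An element is \emph{supported} on $E$ if it acts trivially on $E^\perp$. By the same two theorems, applied to ${\rm SU}(h|_E)$, every subgroup of finite index in $\Gamma_0$ contains a non-trivial element supported on any given large plane.

\begin{lemma}[Large planes]\label{Planes}
\begin{enumerate}[(i)]
\item For every large plane $E$ and every vector $v$ there is a large plane orthogonal to both.
\item Any two large planes are joined by a finite chain of large planes in which consecutive members are orthogonal.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In the first three families the span of $E$ and $v$ has signature $(1,1)$, $(2,1)$ or $(1,2)$. As $n,n'\geq3$, its orthogonal complement is indefinite, so an orthogonal basis of the complement contains two vectors of opposite signs. In the last two families the complement has dimension at least $n-3\geq2$.

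(ii) By (i), two large planes with a common non-zero vector are orthogonal to a common large plane. Any two large planes $E,E'$ meet a third one non-trivially. In the first three families take the span of a positive vector in $E$ and a negative vector in $E'$. In the other two take the span of any independent vectors from $E$ and $E'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2} in higher rank]
By Proposition \ref{Suspension} it suffices to find a subgroup of finite index in $\Gamma_0$ of linked type.

Let $E_0$ be the large plane spanned by the first and the last coordinate vector, and let $t_0\in\Gamma_0$ be non-trivial and supported on $E_0$. Let $\Gamma$ be the normal closure of $t_0$ in $\Gamma_0$. It has finite index by the normal subgroup theorem of Margulis \cite{Ma}, and is therefore generated by $t_0$ and finitely many of its conjugates. Each of these is supported on a large plane.

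By Lemma \ref{Planes}(ii) we can enlarge these generators to a finite family $\cT$ of non-trivial elements $t\in\Gamma$, supported on large planes $E_t$, whose orthogonality graph is connected. For each $t\in\cT$ and each vector $v$ of the basis of $V$, we use Lemma \ref{Planes}(i) to choose a non-trivial $u\in\Gamma$ supported on a large plane $E_u$ orthogonal to $E_t$ and $v$. Let $\cU$ consist of $\cT$ and all these elements. We join $t\in\cT$ to $u\in\cU$ if $E_t\perp E_u$. For every $u\in\cU$ we choose $v_u\in E_u\cap V$ with $uv_u\neq v_u$.

Elements supported on orthogonal planes commute, and each fixes the plane of the other pointwise. This gives (L1). Every basis vector is fixed by a neighbour of any given $t\in\cT$, which gives (L2). Finally $V=(V\cap E_0)\oplus(V\cap E_0^\perp)$. If we choose $v_{t_0}\in V\cap E_0$ to minimize $\nu(t_0v-v)$, then $t_0\equiv1\bmod p^{c_{t_0}}$, which is (L3).
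\end{proof}

\end{document}
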